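\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fo}{\mathfrak{o}}
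\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vd}{\mathrm{vd}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[A gluing formula for $DT_4$ invariants]{A gluing formula for Donaldson-Thomas invariants\\ of Calabi-Yau 4-folds in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a Calabi-Yau 4-fold degenerate to $X_-\cup_Y X_+$. We construct relative moduli stacks of sheaves of any rank on $(X_\pm,Y)$, and prove a degeneration formula for the $DT_4$ virtual classes of stable sheaves with coprime rank and degree. Each term is a pairing of relative invariants in the Donaldson-Thomas cohomology of $Y$. The normal bundle of $Y$ is arbitrary, and the moduli spaces may be singular.
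\end{abstract}
\maketitle

\section{Introduction}
Donaldson and Thomas \cite{DT} suggested that gauge theory in real dimensions three and four has a holomorphic counterpart on Calabi-Yau 3-folds and 4-folds. Both halves of it now exist. On a 3-fold, Thomas' invariants \cite{Th} are refined by the cohomology of a perverse sheaf on the moduli stack \cite{BBDJS}, \cite{KL}, \cite{BBBBJ}. This $DT_3$ cohomology plays the role of Floer homology. On a 4-fold, the $DT_4$ virtual classes of \cite{CL0}, \cite{BJ}, \cite{OT1} give holomorphic Donaldson invariants.

Cao and Leung \cite[Section 2.3]{CL} asked for the gluing law which joins the two halves. If a Calabi-Yau 4-fold degenerates to $X_-\cup_YX_+$, can its invariants be recovered by pairing relative invariants of $(X_\pm,Y)$ in the $DT_3$ cohomology of $Y$? They defined relative invariants when all sheaves are bundles with stable restriction to $Y$, under rigidity or smoothness hypotheses.

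Later work has dealt with ideal sheaves. Cao, Zhao and Zhou \cite{CZZ} proved a degeneration formula for curves and points on local Calabi-Yau 4-folds, when the Hilbert scheme of $Y$ is a global critical locus. Liu \cite{Liu} extended it to normal crossings degenerations, using for curves the Lagrangian classes announced by Khan, Kinjo, Park and Safronov \cite{KKPS}.

In higher rank the moduli spaces themselves have been missing (see the introduction of \cite{DHK}). Stability on $X_-\cup_YX_+$, as used by Gieseker and Li \cite{GL}, depends on how the two halves are glued, so it does not lead to a fibre product. Donaldson \cite{Don} raised this problem for surfaces, and Kuhn \cite{Ku} solved it for fibred surfaces. Here we give a stability condition which is local on the degenerate variety, and deduce the gluing formula. \\

Let $\cX\to C$ be a projective simple degeneration of 4-folds over a pointed curve $(C,0)$. Thus $\cX$ and the fibres $X_t$, $t\neq0$, are smooth, and $X_0=X_-\cup_YX_+$ is a transverse union of two smooth components. We assume that $\omega_{\cX/C}$ is trivial, that $h^{0,1}(X_t)=h^{0,2}(X_t)=0$, and that $Y$ is connected with $H_1(Y,\mathbb Z)=0$.

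Let $N$ be the normal bundle of $Y$ in $X_+$ and let $H$ be relatively ample. On $Y$ we put $d=H^3$, $e=N\cdot H^2$ and $\mu(G)=c_1(G)\cdot H^2/\rk G$. There are two cases.

\textbf{Case I}. [Conical neck] $e>0$.

\textbf{Case II}. [Cylindrical neck] $N$ is trivial.

These cover all such degenerations. Indeed, if $N$ is non-trivial and $e=0$, then $N^2\cdot H<0$ by the Hodge index theorem. Replacing $H$ by $kH+X_+$ with $k\gg0$ makes $e\ne0$, and we may interchange $X_\pm$.

The curve class
\[\gamma=(eH+dY)\cdot H^2\quad\text{on }X_-\]
is non-negative on effective divisors and satisfies $\gamma\cdot Y=0$. So it defines slope stability both on $X_-$ and on the generic fibre of $\cX$. This is the analogue of a metric with a long neck. If $X_t$ has Picard number one, it is ordinary slope stability on $X_t$.

Fix an algebraic class $v\in H^{ev}(\cX,\Q)$ with $v_0=r\geq1$ and $v_1=c_1(\cL)$ for a line bundle $\cL$. We assume throughout that rank and degree are coprime:
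\begin{itemize}
\item[(C)] some positive multiple of $\gamma$ is integral on $\mathrm{Pic}(X_-)$ (on $\mathrm{Pic}(Y)$ in \textbf{Case II}), and its value on $\cL$ is prime to $r$.
\end{itemize}

Let $p:\Delta=\PP(\cO_Y\oplus N)\to Y$. It has a left section $Y_l$ with normal bundle $N$ and a right section $Y_r$ with normal bundle $N^{-1}$. The expansions of $X_0$, $(X_-,Y)$ and $(X_+,Y)$ are the chains
\[X_-\cup\Delta_1\cup\dots\cup\Delta_k\cup X_+,\qquad X_-\cup\Delta_1\cup\dots\cup\Delta_k,\qquad \Delta_1\cup\dots\cup\Delta_k\cup X_+ .\]
The $\Delta_i\cong\Delta$ are called \emph{bubbles}. The double divisors, and the boundary divisor of a pair, are called \emph{nodes}. We fix an irrational number $s$.

\begin{definition}\label{def:stable}
Let $E$ be a perfect complex of rank $r$ on such a chain. Suppose the nodes carry integer \emph{labels} such that $\det E$ restricts to each component as $\cL(m_lY_l-m_rY_r)$. Here $Y_l,Y_r$ are the left and right nodes of the component, when present, and $m_l,m_r$ are their labels.

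(i) $E$ is \emph{transverse} if its derived restriction to each component and each node is a torsion-free sheaf.

(ii) A transverse $E$ is \emph{balanced} at a node with label $m$ if its restriction $G$ to that node satisfies
\[s<\mu_{\min}(G)\le\mu_{\max}(G)<s+e\]
in \textbf{Case I}, and if $G$ is slope-stable and $0\le m<r$ in \textbf{Case II}.

(iii) A bubble is \emph{trivial} if $E$ restricts on it to a pull-back from $Y$.

(iv) $E$ is \emph{stable} if it is transverse, balanced at every node, has no trivial bubble, and is $\gamma$-stable on $X_-$ when $X_-$ is present.
\end{definition}

The \emph{type} of $E$ is the push-forward of $\ch(E)$ to the homology of $X_0$ or of $X_\pm$. Let $\fM_\pm(v_\pm)$ be the stack of stable sheaves of type $v_\pm$ on expansions of $(X_\pm,Y)$. Let $\fB(w)$ be the stack of torsion-free sheaves on $Y$ with Chern character $w$ which satisfy the slope condition in (ii). All moduli stacks are taken modulo scalar automorphisms.

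\begin{theorem}[Section \ref{sec:proper}]\label{thm:A}
(1) Over an \'etale neighbourhood of $0\in C$ there is a proper Deligne-Mumford stack $\fM\to C$ with the following fibres. Its geometric generic fibre is the moduli space of $\gamma$-stable torsion-free sheaves with determinant $\cL$ and Chern character $v$. Its central fibre $\fM_0$ parametrizes the stable sheaves of type $v\cap[X_0]$ on expansions of $X_0$.

(2) $\fM_-(v_-)$ is a proper Deligne-Mumford stack.

(3) Restriction to the boundary is a proper Deligne-Mumford morphism $\fM_+(v_+)\to\fB(v_+|_Y)$.
\end{theorem}

Let $\varphi$ be the $DT_3$ perverse sheaf of $\fB(w)$. Let $\fo$ and $\fo_\pm$ be the local systems of orientations on $\fM$ and of relative orientations on $\fM_\pm$. A \emph{splitting} of $v$ is a pair $(v_-,v_+)$ with sum $v\cap[X_0]$ and with a common restriction $w$ to $Y$.

\begin{theorem}[Theorems \ref{thm:B}, \ref{thm:C}, \ref{thm:D}]\label{thm:main}
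(1) The $DT_4$ virtual class $[\fM_t]^{\vir}$ specializes to the finite sum over splittings
\[\sum_{(v_-,v_+)}\iota_*\big[\fM_-(v_-)\times_{\fB(w)}\fM_+(v_+)\big]^{\vir}\in H_*(\fM_0,\fo),\]
where $\iota$ is the gluing map.

(2) Choose for $\fB(w)$ a chart of sufficiently high level (Definition \ref{def:chart}). Then each pair $(X_\pm,Y)$ has relative invariants
\[Z_+(\tau_+)\in H^*(\fB(w),\varphi),\qquad Z_-(\tau_-)\in H^*(\fB(w),\varphi)^\vee,\qquad\tau_\pm\in H^*(\fM_\pm,\fo_\pm),\]
and the integral of $\tau_-\tau_+$ over $[\fM_-\times_{\fB}\fM_+]^{\vir}$ equals $\langle Z_-(\tau_-),Z_+(\tau_+)\rangle$.

(3) For compatible orientations, and any linear combination $\nu$ of $\mu$-classes,
\[\int_{[\fM_t]^{\vir}}\exp\nu=\sum_{(v_-,v_+)}\big\langle Z_-(\exp\nu_-),\,Z_+(\exp\nu_+)\big\rangle .\]
\end{theorem}

In \textbf{Case II}, $\fB(w)$ is a Gieseker moduli space of stable sheaves on $Y$, and (3) is the formula asked for in \cite{CL}. In \textbf{Case I}, unstable sheaves on $Y$ really occur.

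\begin{example}[The sextic, Example \ref{ex:sextic}]
A sextic 4-fold degenerates with $X_+=\PP^4$ and $Y$ a quintic 3-fold. Theorem \ref{thm:main} applies to its Gieseker moduli spaces of rank $r$ and determinant $\cO(a)$ whenever $\gcd(r,a)=1$.
\end{example}

The inequality in Definition \ref{def:stable} is modelled on the optimal extensions of Chen and Sun \cite{CS}, and \textbf{Case II} follows Kuhn \cite{Ku}. The main difficulty is the existence of limits. We subdivide the degeneration very finely and correct the sheaf one component at a time, from left to right. An energy inequality shows that the nodes which remain unbalanced have arbitrarily small total length. Boundedness and the Nullstellensatz then remove them.

Part (2) of Theorem \ref{thm:main} follows Park \cite{Pa} and \cite{CZZ} in viewing a Lagrangian in a critical locus as a $(-2)$-shifted symplectic fibration. The new point is that $\fB(w)$ always has a smooth cover by a global critical locus from which its rational cohomology can be recovered. We do not use the results announced in \cite{KKPS}.

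\begin{remark}
There are three limitations. First, when $X_t$ has Picard number greater than one we treat only $\gamma$-stability. Second, part (3) assumes orientations, as in \cite{CL}; parts (1) and (2) do not. Third, the chart depends only on $Y$, $w$ and a level, and the pairing is independent of it, but we do not prove that $Z_+$ and $Z_-$ are separately independent of it.
\end{remark}

\section{Review of basic facts}
\subsection{Expansions and boundedness}
Let $\fA\to C$ and $\fA_\pm$ be J. Li's smooth Artin stacks of expanded degenerations and of expanded pairs \cite{Li}, \cite{LW}. The $\fA_\pm$ have dimension zero. The central fibre $\fA_0$ is a reduced normal crossings divisor. Its normalization is $\fA_-\times\fA_+$, the stack of expansions with a marked node.

Since $h^i(X_t,\cO)$ is constant in a semistable family, our hypotheses give $H^1(\cO_{X_0})=H^2(\cO_{X_0})=0$ and $H^1(\cO_{X_\pm})=0$.

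We use Bogomolov's inequality, Grothendieck's lemma \cite[1.7.9]{HL}, and the following theorem.

\begin{theorem}[Maruyama; Langer {\cite[Theorem 4.4]{La}}]\label{thm:ML}
Let $A$ be ample on a smooth projective $n$-fold. Consider a set of torsion-free sheaves of fixed rank, with $c_1$ in a finite set and with $\mu^A_{\max}$ bounded above.

(1) If $\ch_2\cdot A^{n-2}$ is bounded below, the reflexive hulls form a bounded family.

(2) If the constant terms of the Hilbert polynomials are bounded below and the other coefficients are bounded, the sheaves form a bounded family.
\end{theorem}

\subsection{Facts from $DT_3$ theory}
With its fixed-determinant derived structure, $\fB=\fB(w)$ is $(-1)$-shifted symplectic \cite{PTVV}, and its symplectic form is canonically exact \cite[Section 3]{KPS}. Joyce and Upmeier \cite{JU} construct a square root of the canonical bundle on the stack of sheaves on $Y$. It has weight zero for the scalars, so it descends to $\fB$. We fix it.

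This defines a perverse sheaf $\varphi$ with the following property \cite[Theorem 4.8]{BBBBJ}. Let $\pi:Z\to\fB$ be smooth of relative dimension $k$, and let $Z=\Crit(f)\subseteq U$ be a critical chart for the induced d-critical structure. Then
\begin{equation}\label{eq:phi}
\pi^*\varphi[k]\cong\phi_f(\Q_U[\dim U])\otimes\mathfrak q ,
\end{equation}
where $\phi_f$ is the vanishing cycle functor and $\mathfrak q$ is the sign local system which compares the chosen square root with $K_U$.

\subsection{Facts from $DT_4$ theory}
We recall the virtual class in a topological form, close to \cite{OT2} and \cite{Ki}. Constructible sheaves have rational coefficients, $\DD_L$ is the dualizing complex of $L$, and we use the six operations for topological stacks \cite{Kh}.

Let $g:L\to B$ be a $(-2)$-shifted symplectic morphism of Deligne-Mumford type, with $B$ a smooth Artin stack. Let $\vd=\rk\TT_{L/B}$ and let $\fo$ be the sign local system of orientations. The cone stack $\fN=h^1/h^0(\TT_{L/B})$ contains the intrinsic normal cone $\fC$ \cite{BF} and carries a quadratic function $q$. Put $\fN^+=\{\re q\geq0\}$, with projection $\theta:\fN^+\to L$.

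\begin{lemma}\label{lem:thom}
We have $\theta_!\Q\cong\fo[\vd]$, and hence $\theta_*\DD_{\fN^+}\cong\DD_L\otimes\fo[-\vd]$.
\end{lemma}
\begin{proof}
Locally $\TT_{L/B}=[A\to V\to A^*]$ with $V=V_{\mathbb R}\oplus iV_{\mathbb R}$ orthogonal, and $\fN=[\ker(V\to A^*)/A]$. The projection $V^+\to V_{\mathbb R}$ is proper with contractible fibres. So $H_c^*(V^+_x)$ is the orientation line of $V_{\mathbb R,x}$, in degree $\rk V$. It restricts isomorphically to every real subspace of $V_x^+$ of dimension $\rk V$.

The fibre of the kernel is $\Lambda^\perp$, where $\Lambda$ is the isotropic image of $A_x$. The set $(\Lambda^\perp)^+\cong\Lambda\times(\Lambda^\perp/\Lambda)^+$ contains such a real subspace and has the same $H^*_c$. So restriction from $V^+$ to the kernel is an isomorphism on stalks. Dividing by $A$ shifts degrees by $2\rk A$.
\end{proof}

Embed the truncation of $L$ locally, with ideal $I$, in a scheme $V$ smooth over a chart of $B$. A function $f$ on $B$ is a \emph{potential} for $g$ if in all such embeddings $f\in I^2$ and its class in $I^2/I^3$ is $q|_{\fC}$. This is the classical shadow of a locked form in the sense of \cite{Pa}.

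Let $x\in L$ lie over a point $b$ of a chart of $B$. The symplectic form has a class in the Hodge-completed derived de Rham cohomology of $L/B$. It restricts at $x$ to an element
\[f_x\in H^0_{dR}(x/B)=\widehat\cO_{B,b},\]
which is locally constant as $x$ moves in $g^{-1}(b)$ \cite{Bh}, \cite{Pa}.

\begin{lemma}[cf. Park \cite{Pa}]\label{lem:pot}
If $f_x$ is the Taylor series of $f$ for every $x$, then $f$ is a potential.
\end{lemma}
\begin{proof}
The derived de Rham complex of $L/B$ maps to that of the truncation of $L$ over $V$, and then to the $I$-adic completion of $\cO_V$. The Hodge filtration goes to the $I$-adic one. The symplectic form goes to an element of $I^2$ with leading term $q$; this fixes our normalization of $q$. By functoriality, the expansion of this element at $x$ is $f_x$.
\end{proof}

If $0$ is a potential then $\fC\subseteq\{q=0\}$, and the \emph{virtual class} is
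\[[L]^{\vir}=[\fC]\in H^{BM}_{2\dim B}(\fN^+)\cong H^{BM}_{2\dim B+\vd}(L,\fo).\]
For projective $L$ over a point, this is the intersection of the cone with $iV_{\mathbb R}$. It agrees with the Borisov-Joyce and Oh-Thomas classes by \cite{OT2}. The same recipe pulls back any algebraic cycle on a stack over $B$. It commutes with finite push-forward and with Gysin maps, because specialization to the cone does \cite{Man}.

\section{Relative $DT_4$ invariants and the gluing formula}
\subsection{The moduli stacks}\label{sec:moduli}
By the acyclicity lemma, $E$ is transverse exactly when it has Tor-amplitude $\le0$ and, for every $j\geq1$, the locus where $H^{-j}(E\otimes^L k(x))\neq0$ has codimension $>j$ in each component and node. This is an open condition. A transverse complex is a sheaf. By the local criterion of flatness, a family of transverse sheaves is flat over the local model $zz'=t$ of a double divisor.

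The other conditions of Definition \ref{def:stable} are open as well. Only $\gamma$-stability needs comment. In \textbf{Case II} it follows from stability on the first node. In \textbf{Case I}, a saturated subsheaf restricts to a subsheaf on the first node, so its degree there is bounded above. If it destabilizes, its $H$-degree is therefore bounded below, and Grothendieck's lemma applies.

We give $\fM$ and $\fM_\pm$ their fixed-determinant derived structures. The tangent complexes relative to $\fA$ and $\fA_\pm$ are $R\mathrm{Hom}(E,E)_0[1]$. By \cite{PTVV} and \cite{Cal}, in the family form used in \cite{CZZ}:
\begin{itemize}
\item $\fM\to\fA$ is $(-2)$-shifted symplectic;
\item the restriction maps $\rho_\pm:\fM_\pm\to\fB$ give Lagrangians in $\fB\times\fA_\pm$ relative to $\fA_\pm$.
\end{itemize}
To define these structures modulo scalars, pull them back along $E\mapsto E^\vee\otimes E$ and divide by $2r$. On trace-free parts this gives the Serre pairing. The closed form is then the integral, against the volume form, of the component $\kappa_2$ of
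\[\kappa(E)=\ch(E)\exp(-c_1(E)/r).\]

The Lagrangian structure gives $(\det\TT_{\fM_\pm/\fA_\pm})^2\cong\rho_\pm^*\det\TT_\fB$. The local square roots of this isomorphism define $\fo_\pm$, and the global ones are the relative orientations of \cite{CL}. On a fibre product, determinants give $\fo\cong\fo_-\boxtimes\fo_+$. Universal signs, which depend only on ranks, are absorbed in such identifications.

\subsection{Degeneration of the virtual class}
\begin{lemma}\label{lem:hodge}
Let $E\in\fM_0$ live on the expansion $W$. The pull-back of $\ch(E)$ to a nearby smooth fibre $X_t$ is $v|_{X_t}$. Moreover $0$ is a potential for $\fM\to\fA$.
\end{lemma}
\begin{proof}
Let $\alpha\in H^{2j}(X_t,\Q)$ be the difference of the two classes. It is orthogonal to the image of $H^*(X_0)$, because $E$ has type $v\cap[X_0]$. By the invariant cycle theorem, $\alpha$ lies in the image of the logarithm of monodromy. That operator has square zero, so $\alpha\in W_{2j-1}$ in the limit mixed Hodge structure. Chern classes lie in $F^j$, and a rational class in $F^j\cap W_{2j-1}$ vanishes.

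Take a smooth chart $B\to\fA$ with universal expansion $\cW$. The de Rham class of the symplectic form comes from the absolute de Rham class of $\kappa_2$. Hence $f_E$ is the image of $\kappa_2(E)$ under the map
\[H^4(W,\C)\to H^4(\widehat\cW,\cO)\cong\widehat\cO_{B,b}\]
induced by $\C\subseteq\cO$, where $\widehat\cW$ is the completion along $W$. So $f_E$ is the Taylor series of the holomorphic function $b'\mapsto\int_{\cW_{b'}}\kappa_2(E)\wedge\Omega_{b'}$, where $\Omega$ is the volume form. (For smooth families this is \cite[Theorem D]{Pa}.) On smooth fibres the class has type $(2,2)$ by the first part, so the function vanishes. The same holds at points of $\fM_t$. Now apply Lemma \ref{lem:pot}.
\end{proof}

\begin{theorem}\label{thm:B}
The Gysin restriction of $[\fM]^{\vir}$ to the fibre over $t\neq0$ is $[\fM_t]^{\vir}$. Its Gysin restriction to the fibre over $0$ is the finite sum
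\[\sum_{(v_-,v_+)}\iota_*\big[\fM_-(v_-)\times_{\fB(w)}\fM_+(v_+)\big]^{\vir}.\]
\end{theorem}
\begin{proof}
The first statement is compatibility with Gysin maps. For the second, $[\fA_0]$ is the push-forward of $[\fA_-\times\fA_+]$. So it suffices to identify $\fM\times_\fA(\fA_-\times\fA_+)$.

A perfect complex on a chain with a marked node is a pair of perfect complexes on the two halves, together with an isomorphism along the node. This holds in derived families. Every condition of Definition \ref{def:stable} concerns a single component or a single node. Therefore
\[\fM\times_\fA(\fA_-\times\fA_+)=\bigsqcup_{(v_-,v_+)}\fM_-(v_-)\times_{\fB(w)}\fM_+(v_+).\]
The symplectic form on the left is that of the Lagrangian intersection on the right, by the gluing property of the mapping stack construction \cite{Cal}, \cite{CHS}. The union is finite because $\fM$ has finite type.
\end{proof}

\subsection{Relative invariants}
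\begin{definition}\label{def:chart}
A \emph{chart of level $n$} for $\fB$ consists of the following data.

(i) A smooth variety $U$, and a function $f$ on $U$ whose only critical value is $0$.

(ii) A Lagrangian correspondence $\Crit(f)\leftarrow Z\xrightarrow{\ \pi\ }\fB$, in which $\pi$ is smooth and the map to the derived critical locus is an isomorphism on truncations.

(iii) Classes $p_i\in H^{4i}(Z,\Q)$, $i\ge1$, such that the cohomology of every fibre of $\pi$ is $\Q[p_1,p_2,\dots]$ in degrees $\le n$.
\end{definition}

Write $\vd_\pm=\rk\TT_{\fM_\pm/\fA_\pm}$. The next theorem is proved in Section \ref{sec:lag}.

\begin{theorem}\label{thm:C}
Charts of every level exist. A chart and the Lagrangian $\fM_+$, respectively $\fM_-$, determine linear maps
\[Z_+:H^{j+\vd_+}(\fM_+,\fo_+)\to H^j(\fB,\varphi),\qquad Z_-:H^{\vd_--j}(\fM_-,\fo_-)\to H^j(\fB,\varphi)^\vee .\]
The first is defined once the level is large in terms of $\fB$ and $j$, and the second once the level exceeds $2\dim\fM_-$. They satisfy
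\[\int_{[\fM_-\times_\fB\fM_+]^{\vir}}\tau_-\tau_+=\langle Z_-(\tau_-),Z_+(\tau_+)\rangle .\]
\end{theorem}

Let $\alpha\in H^{ev}(\cX,\Q)$ and let $P$ be a polynomial in the classes $\kappa_i$ of the twisted universal sheaf. The \emph{$\mu$-class} $\mu(\alpha,P)\in H^*(\fM,\Q)$ is the integral of $\alpha P$ along the fibres of the universal expansion. Let $\nu$ be a linear combination of such classes with formal coefficients, and let $\nu_\pm$ be the same expression on $\fM_\pm$. Trivializations of $\fo$ and of the $\fo_\pm$ are \emph{compatible} if they correspond under $\fo\cong\fo_-\boxtimes\fo_+$ for every splitting.

\begin{theorem}\label{thm:D}
For compatible orientations and charts of sufficiently high level,
\[\int_{[\fM_t]^{\vir}}\exp\nu=\sum_{(v_-,v_+)}\big\langle Z_-(\exp\nu_-),\,Z_+(\exp\nu_+)\big\rangle .\]
\end{theorem}
\begin{proof}
Since $\fM\to C$ is proper, the integral can be computed on the central fibre. The fundamental class of a chain is the sum of those of its two halves, so $\iota^*\nu=\nu_-+\nu_+$. Apply Theorems \ref{thm:B} and \ref{thm:C}.
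\end{proof}

\section{Examples}
\begin{example}[The sextic and the pair $(\PP^4,Q)$]\label{ex:sextic}
Take general forms $F_i$ of degree $i$ on $\PP^5$. In the family $F_1F_5+tF_6=0$, blow up the divisor $\{t=F_5=0\}$. Then $X_+=\PP^4$, and $Y=Q$ is a quintic 3-fold with $N=\cO(5)$. The component $X_-$ is the blow-up of a quintic 4-fold along $\{F_1=F_6=0\}$.

Let $h$ be the hyperplane class and take $H=6h+X_+$. Then $d=5$ and $e=25$. The group $\mathrm{Pic}(X_-)$ is generated by $h$ and $Y$, so we can scale $\gamma$ to have $\gamma\cdot h=1$. For $\cL=\cO(a)$, condition (C) reads $\gcd(r,a)=1$. For general $t$, the fibre $\fM_t$ is the Gieseker moduli space on the sextic.

Consider the rank five bundle $E=\Omega_{\PP^5}(1)$ on $\cX$. It is $\gamma$-stable on $X_-$. Indeed, the determinant of a subsheaf of rank $k<5$ maps to $\wedge^kE\subseteq\wedge^k\C^6\otimes\cO$, so it has degree $\le0$. Degree zero would give a constant section of $\wedge^kE$ on $X_-\setminus Y$, and there is none. So the degree is at most $-1<-k/5$. On the other hand
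\[E|_Y=\Omega_{\PP^4}(1)|_Y\oplus\cO_Y\]
has Harder-Narasimhan slopes $-5/4$ and $0$. For $-25<s<-5/4$, the bundle $E|_{X_0}$ is therefore the stable limit of $E|_{X_t}$. Its restriction to $Y$ is unstable and its restriction to $\PP^4$ is not simple. This is why $\fB$ and $\fM_+$ have to be Artin stacks.
\end{example}

\begin{example}[Pencils of quintics]
Let $\cX$ be a general divisor of bidegree $(1,5)$ in $\{xy=tz^2\}\times\PP^4$. Then $X_t\subseteq\PP^1\times\PP^4$ has bidegree $(2,5)$, and $X_\pm$ are total spaces of pencils of quintics with a common member $Y$. This is \textbf{Case II}. A sheaf on $X_t$ is $\gamma$-stable when it is stable on the generic fibre of $X_t\to\PP^1$. Here $\fB(w)$ is projective, so $H^*(\fB(w),\varphi)$ is the finite-dimensional state space proposed in \cite{CL}.
\end{example}

\section{Appendix on properness}\label{sec:proper}
This section proves Theorem \ref{thm:A}.

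\subsection{Two inequalities}
On $X_\pm$, the product of two divisor classes will mean their product with $H^2$. This form has exactly one positive direction. We put $\disc E=(c_1^2-2\rk(E)\ch_2)\cdot H^2$.

\begin{lemma}\label{lem:bog}
Let $D=eH+dY$ on $X_-$, or $D=Y$ on $X_+$. Let $E$ be torsion-free of rank $r$. Assume that $E$ is $D$-stable, or that we are in \textbf{Case I} and $\mu^D_{\max}(E)-\mu^D(E)$ is bounded. Then $\disc E$ is bounded below, and $\mu^H_{\max}(E)-\mu^H(E)$ is bounded in terms of $\disc E$. The bounds do not depend on $c_1(E)$.
\end{lemma}
\begin{proof}
The class $D$ is non-negative on effective divisors, and $D\cdot H>0$. Also $D^2\geq0$, with strict inequality in \textbf{Case I}. For an extension $0\to F'\to F\to F''\to0$ of torsion-free sheaves of ranks $r',r''$, put $\xi=c_1(F')/r'-c_1(F'')/r''$. Then
\begin{equation}\label{eq:disc}
\frac{\disc F}{r'+r''}=\frac{\disc F'}{r'}+\frac{\disc F''}{r''}-\frac{r'r''}{r'+r''}\,\xi^2 .
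\end{equation}
We break $E$ into $H$-semistable pieces by at most $r-1$ such steps. Below, $a$ denotes a positive constant.

First break $E$ into $D$-stable pieces. This is needed only in \textbf{Case I}. In these steps $\xi\cdot D$ is bounded, so $-\xi^2\geq a^{-1}(\xi\cdot H)^2-a$ by the Hodge index theorem.

A $D$-stable sheaf is stable for $D_u=D+uH$ when $u>0$ is small. If it is not $H$-semistable, take the largest $u$ for which it is $D_u$-semistable. By Grothendieck's lemma it is an extension of two $D_u$-semistable sheaves with $\xi\cdot D_u=0$. Continue with these two, increasing $u$. In each such step the Hodge index theorem gives
\begin{equation}\label{eq:hi}
(\xi\cdot H)^2\le-\xi^2\,(H\cdot D_u)^2/D_u^2\le-a(1+u^{-1})\,\xi^2 .
\end{equation}

The final pieces satisfy Bogomolov's inequality. By \eqref{eq:disc}, $\disc E$ is bounded below, and every $-\xi^2$ is bounded in terms of $\disc E$. At the first wall of a $D$-stable sheaf we have $u|\xi\cdot H|=|\xi\cdot D|\geq r^{-2}$. Together with \eqref{eq:hi}, this bounds $u$ away from zero. Hence all $\xi\cdot H$ are bounded.
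\end{proof}

For a sheaf on $\Delta$ or $X_+$, put $\deg=c_1\cdot Y_l\cdot H^2$, and define slopes with this degree. A torsion-free sheaf is called \emph{moderate} under the following condition.
\begin{itemize}
\item In \textbf{Case I}: its subsheaves have slope $<s+e$, and its torsion-free quotients have slope $>s$.
\item In \textbf{Case II}: it is stable and $0\le m_l<r$.
\end{itemize}
A sheaf which is balanced at $Y_l$ is moderate. Moderation is not affected by modifying the sheaf along $Y_r$ or in codimension two.

In \textbf{Case I} let $c=s+e/2$, and let $\delta$ be the distance from $s$ to $\frac1{r!}\mathbb Z$. In \textbf{Case II} let $c=\mu(\cL|_Y)/r$ and $\delta=1/r$. The \emph{energy} of a sheaf on a component is
\[\epsilon(E)=-\ch_2(E)\cdot H^2+c\,(m_l-m_r),\]
where an absent label counts as $0$. On a bubble, $m_l-m_r$ is the degree of $E$ on a fibre of $p$.

Call a torsion-free sheaf $E$ on $\Delta$ \emph{generically trivial} if it is trivial on the generic fibre of $p$. Then $p_*E(-Y_r)=0$, and $T=R^1p_*E(-Y_r)$ is a torsion sheaf. The projective bundle formula shows that $E$ is a pull-back away from the support of $T$, and that
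\begin{equation}\label{eq:K}
[E]=p^*[E|_{Y_r}]-i_*[T],\qquad i:Y_l\hookrightarrow\Delta .
\end{equation}
We say that $E$ is \emph{$j$-trivial} if moreover $T$ has codimension $\geq j$ in $Y$. Thus $4$-trivial means trivial. If $E$ is $(j-1)$-trivial, then by \eqref{eq:K} the number $-\ch_j(E)\cdot H^{4-j}$ is a non-negative integer, and it vanishes exactly when $E$ is $j$-trivial.

\begin{lemma}\label{lem:energy}
Let $E$ be moderate on $\Delta$, with generic splitting type $\bigoplus\cO(k_j)^{r_j}$, where $k_1>\dots>k_b$. Then $\epsilon(E)\geq0$. Suppose also, in \textbf{Case II}, that $0\le m_r<r$. Then $\epsilon(E)\geq\delta\max|k_j|$, and $\epsilon(E)\geq\delta$ unless $E$ is $2$-trivial.
\end{lemma}
\begin{proof}
Extend the Harder-Narasimhan filtration of the generic fibre by saturated subsheaves. Its factors are $F_j=F_j'(k_jY_l)$ with $F_j'$ generically trivial. Put $n_j=-\ch_2(F_j')\cdot H^2\geq0$ and $x_j=\deg F_j-cr_j$. Then
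\[\epsilon(E)=\sum_j\Big(n_j-k_jx_j+\frac e2\,r_jk_j^2\Big).\]

In \textbf{Case I}, moderation gives
\[\sum_{i\le j}x_i\le\Big(\frac e2-\delta\Big)\sum_{i\le j}r_i,\qquad\sum_{i\geq j}x_i\geq-\Big(\frac e2-\delta\Big)\sum_{i\geq j}r_i .\]
Sum by parts, separately over the positive and the negative $k_j$. This gives $\sum k_jx_j\le(\frac e2-\delta)\sum r_j|k_j|$. As $k_j^2\geq|k_j|$, we get $\epsilon(E)\geq\sum n_j+\delta\sum r_j|k_j|$.

In \textbf{Case II}, $\sum x_i=0$, and $\sum_{i\le j}x_i\le-\delta$ for $j<b$. So $\epsilon(E)\geq\sum n_j+\delta(k_1-k_b)$. If both labels lie in $[0,r)$, then $|\sum r_jk_j|<r$, and hence $k_1\geq0\geq k_b$.
\end{proof}

\subsection{Boundedness}
A set of Chern characters is called bounded if it is finite modulo numerical equivalence.

\begin{lemma}\label{lem:higher}
On a smooth projective 4-fold, consider torsion-free sheaves with bounded reflexive hulls and with $\ch_i$ bounded for $i<j$, where $2\le j\le4$. Then $\ch_j\cdot A^{4-j}$ is bounded above for every semiample $A$. If it is bounded below for one ample $A$, then $\ch_j$ is bounded.
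\end{lemma}
\begin{proof}
For $j=2$, use that $\ch_2(E^{\vee\vee})-\ch_2(E)$ is an effective cycle. For $j=4$, use Theorem \ref{thm:ML}(2). For $j=3$, apply that theorem on the generic member of a multiple of $|A|$. The last assertion for $j=3$ follows from the upper bounds for $A'$ and for $kA-A'$, where $A'$ is any ample class and $k\gg0$.
\end{proof}

We need boundedness for a class larger than that of stable sheaves. Consider chains $W_0\cup\Delta_1\cup\dots\cup\Delta_k\cup W_{k+1}$, where $W_0$ is $X_-$ or $\Delta$, and $W_{k+1}$ is $X_+$ or $\Delta$. Write $E_i$ for the restriction of $E$ to the $i$-th component. Transversality is not required at the right boundary.

\begin{proposition}\label{prop:bounded}
The transverse sheaves satisfying the following conditions form a bounded family. In particular $k$ is bounded.

(a) If $W_0=X_-$, then $E_0$ satisfies the hypothesis of Lemma \ref{lem:bog}. If $W_0=\Delta$, then $E$ is balanced at the left boundary, with fixed Chern character there.

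(b) $E_{k+1}$ is moderate. For $1\le i\le k$, $E_i$ is non-trivial, and it is moderate or generically trivial.

(c) The numbers $\ch_j(E)\cdot H^{4-j}$ and the boundary labels are fixed. In \textbf{Case II} these labels lie in $[0,r)$.
\end{proposition}
\begin{proof}
\emph{Step 1: energy.} The left label of a moderate component lies in a fixed interval of length $r$. Labels do not change across a generically trivial bubble. So by (b) all labels are bounded, and in \textbf{Case II} they lie in $[0,r)$.

The sum of the energies is fixed by (c). Each energy is bounded below by Lemmas \ref{lem:bog} and \ref{lem:energy}, and a bubble which is not $2$-trivial has energy at least $\delta$. Hence the energies, the splitting types, and the number of bubbles which are not $2$-trivial are all bounded.

\emph{Step 2: reflexive hulls and $\ch_2$.} On $X_\pm$ these are bounded by Lemma \ref{lem:bog}, Theorem \ref{thm:ML}(1) and Lemma \ref{lem:higher}. If they are bounded on a component, then they are bounded on its right double divisor. Indeed, by transversality the sheaf is locally free at the codimension one points of that divisor. If $W_0=\Delta$, they are bounded on the left boundary by (a).

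We now move along the chain from left to right. Suppose they are bounded for $G=E_i|_{Y_l}$ on a copy of $\Delta$. If $E_i$ is $2$-trivial, its hull and its $\ch_2$ are those of $p^*G$, and nothing changes.

Otherwise fix an ample class $A=aH+Y_l$. A saturated subsheaf $F\subseteq E_i$ has $c_1(F)=p^*c_1(F|_{Y_l})+k_FY_r$, where $k_F$ is bounded above by the splitting type. As $F|_{Y_l}\subseteq G$, the class $c_1(F|_{Y_l})$ is a bounded multiple of $H$ minus an effective class. So $\mu^A_{\max}(E_i)$ is bounded. Furthermore, for every $j$,
\begin{equation}\label{eq:A}
\ch_j(E_i)\cdot A^{4-j}=a^{4-j}\ch_j(E_i)\cdot H^{4-j}+\ch_j(G)\cdot(\text{a fixed class on }Y).
\end{equation}
So the hull and $\ch_2$ of $E_i$ are bounded. This second alternative occurs a bounded number of times.

\emph{Step 3: $j=3,4$.} Suppose that all $\ch_{j-1}(E_i)$ are bounded, and that only a bounded number of components are not $(j-1)$-trivial bubbles. On these components $\ch_j(E_i)\cdot H^{4-j}$ is bounded above, by Lemma \ref{lem:higher}. On the others it is a non-positive integer. The sum is fixed. So each term is bounded, and only a bounded number of bubbles are not $j$-trivial.

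A $j$-trivial bubble has the same $\ch_j$ on its two nodes, by \eqref{eq:K}. Moving from left to right again, \eqref{eq:A} and Lemma \ref{lem:higher} bound all $\ch_j(E_i)$.

After the step $j=4$, the number $k$ is bounded, and the $E_i$ are bounded by Theorem \ref{thm:ML}(2). The gluing isomorphisms form a space of finite type.
\end{proof}

\subsection{Uniqueness of limits}
Let $R=\C[[t]]$, with fraction field $K$. We make finite extensions freely, keeping the names $R$, $K$ and the normalization $\mathrm{val}(t)=1$.

Let $E_K$ be a torsion-free sheaf, with determinant as in Definition \ref{def:stable}, on one of the smooth $K$-varieties $X_K$, $X_{-,K}$, $\Delta_K$, $X_{+,K}$. A \emph{model} $\cW$ of this variety is a family over $R$ whose special fibre is a chain. At a double divisor it has local equation $zz'=t^\ell$, and we call $\ell$ the \emph{length} of that node. After a base change, any two models are dominated by a regular one.

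A \emph{lattice} along a component is a free submodule of rank $r$ of the generic stalk of $E_K$, over the local ring of that component. A choice of lattices $\Lambda_i$ defines an $R$-flat extension of $E_K$, consisting of the sections which lie in every $\Lambda_i$. On a regular model, this sheaf is torsion-free on each component and locally free at the generic points of the nodes. Every transverse extension is recovered from its lattices in this way.

Inserting a component into a model pulls back a transverse extension to a transverse extension with a trivial bubble. Conversely a trivial bubble can be contracted, since near its fibres the sheaf has a finite resolution by pulled-back vector bundles.

\begin{lemma}\label{lem:unique}
Let $E,E'$ be transverse extensions of $E_K$ on a regular model, with lattices $\Lambda_i,\Lambda_i'$ along its components $W_i$.

(1) If both are balanced at $W_i\cap W_{i+1}$ and $\Lambda_i\subseteq\Lambda_i'$, then $\Lambda_{i+1}\subseteq\Lambda'_{i+1}$.

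(2) If $W_0=X_-$ and both are $\gamma$-stable on it, then $\Lambda_0'$ is a scalar multiple of $\Lambda_0$.

(3) If $W_0=\Delta$ and both restrict on the left boundary to the same balanced extension $G_R$ of $E_K|_{Y_l}$, then $\Lambda_0=\Lambda_0'$.
\end{lemma}
\begin{proof}
Let $u$ be a uniformizer, and let $a_j$ be maximal with $\Lambda_j\subseteq u^{a_j}\Lambda'_j$. The identity of $E_K$ gives a map $E\to E'(-\sum a_jW_j)$ which is non-zero on every component.

(1) Restrict this map to $W_{i+1}$, and divide by its order of vanishing $b\geq0$ along the node. We obtain a non-zero map
\[G\to G'\otimes N^{a_{i+1}-a_i-b}\]
on the node. In \textbf{Case I} this forces $s<s+e+(a_{i+1}-a_i-b)e$, so $a_{i+1}\geq a_i$.

In \textbf{Case II} the map is injective, by stability. So $\Lambda_{i+1}=u^{a_{i+1}}\Lambda'_{i+1}$, and likewise $\Lambda_i=u^{a_i}\Lambda_i'$. The two labels then differ by $r(a_{i+1}-a_i)$, so $a_{i+1}=a_i$.

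(2) A non-zero map between $\gamma$-stable sheaves of equal rank and slope on $X_-\setminus Y$ is generically invertible.

(3) The map $u^{-a_0}$ preserves $G_R$, so $a_0\le0$. If $a_0<0$, its reduction vanishes along $Y_l$, and we get a non-zero map $G\to G\otimes N^{-b}$ with $b\geq1$. This is impossible in \textbf{Case I}. In \textbf{Case II} it gives $\Lambda_0=u^{a_0}\Lambda_0'$, which contradicts the equality of the boundary values. So $\Lambda_0\subseteq\Lambda_0'$, and we conclude by symmetry.
\end{proof}

\subsection{Existence of limits}
The first lemma is Tevelev's flattening argument \cite{Te}; compare \cite{LW} and \cite{KH}.

\begin{lemma}\label{lem:flat}
Let lattices be given on a regular model. After a base change and a further expansion, there is an extension of $E_K$ which is transverse at the double divisors, is unchanged in codimension one on the old components, and is generically trivial on the new ones. It can also be made transverse at any boundary divisor on which $E_K$ is torsion-free.
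\end{lemma}
\begin{proof}
Let $E$ be the extension defined by the lattices. Generators of a twist of $E^\vee$ embed $E$ in a vector bundle $V$. The quotient $Q=V/E$ is locally free wherever $E$ is.

Near the node $W_i\cap W_{i+1}$, let $P$ be the $\C^*$-torsor of $\cO(W_i)$. The equations of the two components give a smooth equivariant map $P\to S=\Spec R[z,z']/(zz'-u)$, with $u$ a uniformizer. Let $\bar P$ be the closure of its graph in $\PP(\cO\oplus\cO(W_i))\times_RS$. The pull-back of $Q$ to $\bar P$ is flat over the open orbit $S_K$, by homogeneity.

Take the normalized closure $S'$ of $S_K$ in the relative Quot scheme. It is an equivariant modification of $S$, hence toric. After a base change, it is dominated by the insertion of a reduced chain of rational curves. The quotient of $P\times_SS'$ by $\C^*$ is then an expansion at the node, on which the strict transform $Q'$ of $Q$ is flat over $[S'/\C^*]$.

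So the kernel of $V\to Q'$ restricts to a subsheaf of $V$ on every component and node, with no higher Tor. Over the generic point of the old node it is the pull-back of $E$, and away from that node nothing has changed. At a boundary divisor, use $S=\mathbb A^1_R$; the hypothesis says that $Q$ is already flat over $\mathbb A^1_K$.
\end{proof}

Now let $\cZ$ be a model with two components, $W_-\in\{X_-,\Delta\}$ and $W_+\in\{X_+,\Delta\}$. If there is a right boundary, we assume that $E_K$ is balanced there, but we impose no condition there on its extensions. A lattice $\Lambda$ along $W_-$ is called \emph{good} in either of the following situations.
\begin{itemize}
\item $W_-=X_-$, and the reduction is $\gamma$-stable.
\item $W_-=\Delta$, and the extension restricts on the left boundary to a flat family $G_R$ of balanced torsion-free sheaves.
\end{itemize}

\begin{lemma}\label{lem:moderate}
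Let $\Lambda$ be good, or let $\Lambda$ be any lattice along $X_-$ in \textbf{Case I}. On any regular model dominating $\cZ$, there are lattices starting with $\Lambda$ for which every component after the first is moderate.
\end{lemma}
\begin{proof}
We choose the lattices from left to right. Changing the lattice along $W_i$ alters $E_{i-1}$ only along its right node. So it preserves what has been achieved. Consider
\[\epsilon_{<i}=\sum_{j<i}\epsilon(E_j).\]
This is bounded below as the lattice along $W_i$ varies. Indeed, the copies of $\Delta$ contribute non-negatively by Lemma \ref{lem:energy}. On $X_-$, with label $m$,
\[2r\,\epsilon(E_0)=\disc E_0-(\cL-mY)^2-2rcm .\]
The first term is bounded below by Lemma \ref{lem:bog}. The rest is a quadratic in $m$ with leading coefficient $e>0$ in \textbf{Case I}, and is constant in \textbf{Case II}.

Suppose $E_i$ has a torsion-free quotient $Q$ of slope $<c-e/2$. Replace $E$ by $\ker(E\to Q)$. The left label of $W_i$ increases by $\rk Q$. By Riemann-Roch for $Y\subseteq W_{i-1}$, the number $-\ch_2(E_{i-1})\cdot H^2$ increases by $\deg Q+\frac e2\rk Q$. So $\epsilon_{<i}$ changes by
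\[\deg Q-(c-e/2)\rk Q\le-\delta .\]
Suppose instead that $E_i$ has a saturated subsheaf $F$ of slope $>c+e/2$. Replace $E$ by $\ker(E\to E_i/F)(W_i)$. The same computation shows that $\epsilon_{<i}$ changes by $(c+e/2)\rk F-\deg F\le-\delta$.

Hence the process stops. In \textbf{Case I} the result is moderate. In \textbf{Case II} it is semistable, hence stable by (C), and scaling the lattice brings the label into $[0,r)$.
\end{proof}

\begin{proposition}\label{prop:exist}
Suppose there is a good lattice along $W_-$. After a base change, $E_K$ has an extension on a model dominating $\cZ$ which is transverse and balanced at all double divisors. Its lattice along $W_-$ is good, with the same $G_R$ if $W_-=\Delta$.
\end{proposition}
\begin{proof}
For each large divisible $n$, subdivide $\cZ$ into nodes of length $1/n$. Apply Lemma \ref{lem:moderate}, and then Lemma \ref{lem:flat}. Call the result $E^{(n)}$. After contracting trivial bubbles, the special fibres of the $E^{(n)}$ satisfy Proposition \ref{prop:bounded} with the same data for all $n$. In particular they have fewer than $b$ non-trivial bubbles, with $b$ independent of $n$.

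Before contracting, cut the chain at the non-trivial bubbles. This leaves at most $b$ segments. A segment of length $>1/n$ contains in its interior a component of the original subdivision. That component is both moderate and trivial, so all nodes of the segment are balanced. Thus \emph{the unbalanced nodes of $E^{(n)}$ have total length at most $b/n$}.

Consider the stack of expansions of $\cZ$ in which each double divisor is coloured white or black. It is \'etale over the stack of expansions. The product $\sigma$ of the smoothing parameters of the black nodes is a section of a line bundle on it. Over this stack, consider the stack of transverse sheaves which are balanced at the white nodes. If $W_-=\Delta$, add to the data an isomorphism with $G_R$ on the left boundary. If $W_-=X_-$ and we are in \textbf{Case I}, require $\gamma$-stability on $X_-$.

Contract the trivial bubbles of $E^{(n)}$ and colour its unbalanced nodes black. This gives a point of the stack over an extension of $R$, whose generic point is $E_K$. By boundedness, all these points lie in one open substack of finite type. Let $\mathfrak S$ be the reduced closure of the point $E_K$ in that substack.

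Suppose $\sigma$ vanishes at every point of the special fibre of $\mathfrak S$. Then $t$ divides $\sigma^a$ on $\mathfrak S$ for some $a$. Pulling back to $E^{(n)}$ gives
\[1\le a\,\mathrm{val}(\sigma)\le ab/n,\]
which is false for large $n$. So some closed point of the special fibre has no black node. As $\mathfrak S$ is of finite type, this point is the limit of $E_K$ over a finite extension of $R$. That family is the required extension. (In \textbf{Case II}, $\gamma$-stability follows from balance.)
\end{proof}

\begin{lemma}\label{lem:langton}
If $W_-=X_-$ and $E_K$ is $\gamma$-stable, there is a good lattice.
\end{lemma}
\begin{proof}
In \textbf{Case II}, $|Y|$ is a base point free pencil on $X_-$. The line bundle on $X_0$ glued from $\cO_{X_-}(Y)$ and $\cO_{X_+}$ has no $H^1$. It extends over $R$ because $H^2(\cO_{X_0})=0$. So in all cases the pencil extends to a morphism $\cZ\to\PP^1_R$, and $\gamma$-stability is stability on the generic fibre over $\PP^1$. Apply Langton's theorem \cite{Lt}, \cite{Mar} over the local ring of $\PP^1_R$ at the generic point of its special fibre, and use (C).

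In \textbf{Case I} we start with Langton's procedure on $\cZ^\circ=\cZ\setminus W_+$, whose special fibre is $X_-\setminus Y$. Let $E^j$ be the extension given by a lattice $\Lambda^j$, and let $\bar E^j$ be its reduction. If $\bar E^j$ is not semistable, let $F^j$ be its maximal destabilizing subsheaf, and put $E^{j+1}=\ker(E^j\to\bar E^j/F^j)$. There is an exact sequence
\[0\to\bar E^j/F^j\to\bar E^{j+1}\to F^j\to0 .\]
So the slope of $F^j$ does not increase with $j$, and when it stays the same, $F^{j+1}\to F^j$ is injective.

Suppose the procedure does not stop. After renumbering, all $F^j$ have the same slope and the same rank $k<r$. For $j\geq1$, the image of $\bar E^j\to\bar E^0$ is a subsheaf $I^j\subseteq F^0$ isomorphic to $F^{j-1}$. The module $\Lambda^0/\Lambda^j$ is killed by the $j$-th power of the maximal ideal, has length $j(r-k)$, and has $r-k$ generators. So it is free modulo that power, and $\bigcap_j\Lambda^j$ has rank at most $k$.

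Complete each $\Lambda^j$ to a transverse extension by Lemmas \ref{lem:moderate} and \ref{lem:flat}, and contract trivial bubbles. The special fibres are bounded by Proposition \ref{prop:bounded}. So there is an $a$, independent of $j$, with the following property. After twisting by $aH$ and by a divisor supported on the components other than $X_-$, they are globally generated and have no higher cohomology. Their sections lift. Hence $E^j(aH)$ is generated on $\cZ^\circ$ by
\[\Gamma^j=H^0(E_K(aH))\cap\Lambda^j .\]

The $\Gamma^j$ are decreasing finite $R$-modules. Their images in $\Gamma^0\otimes_R\C$ stabilize. As $R$ is complete, the stable image is the image of $\bigcap\Gamma^j$. Consider the saturation of the subsheaf of $E^0$ generated by $\bigcap\Gamma^j$. It has rank at most $k$, and its reduction contains $I^j$ for large $j$. So it has rank $k$ and destabilizes $E_K$, a contradiction.

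Thus the procedure stops at a semistable reduction, which is stable by (C).
\end{proof}

It remains to treat boundary divisors.

\begin{lemma}\label{lem:left}
Let $Y_K$ be a boundary divisor. Let $G_R$ be a flat family of torsion-free sheaves extending $E_K|_{Y_K}$. Then some extension of $E_K$ is transverse at the double divisors and at this boundary, and has boundary value $G_R$.
\end{lemma}
\begin{proof}
Lift a basis of the lattice of $G_R$ to a basis of $E_K$ at the generic point of $Y_K$. Blow up the ideal $(I_Y,t^x)$ with $x\gg0$. Then the closure of the locus where the lifted sections fail to be a basis no longer contains the special fibre of the boundary. Along the new component take the lattice which they span. Pass to a regular model, choose the other lattices arbitrarily, and apply Lemma \ref{lem:flat}. The boundary value is a flat family of torsion-free sheaves with the same lattice as $G_R$, so it equals $G_R$.
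\end{proof}

\begin{lemma}\label{lem:right}
Let $E_K$ live on $W_K$, where $W=X_-$ or $\Delta$. Suppose it is transverse and balanced at the right boundary, and that there is a good lattice along the special fibre of $W\times\Spec R$. Then $E_K$ has an extension with this lattice which is transverse and balanced at all nodes, including the right boundary.
\end{lemma}
\begin{proof}
Components of models expanded at the right boundary are indexed by their \emph{position}, which is the valuation along them of an equation of $Y$. For $x\in\mathbb N$, let $\cZ^x$ be the blow-up of $(I_Y,t^x)$. Its components have positions $0$ and $x$.

Proposition \ref{prop:exist} gives an extension $E^x$ on a model dominating $\cZ^x$. By Lemma \ref{lem:unique} we may assume that it has the given first lattice, and its lattice at a given position does not depend on $x$. By Proposition \ref{prop:bounded}, its number of non-trivial bubbles is bounded independently of $x$.

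The boundary value of $E_K$ has a balanced extension over $R$. To see this, extend its Harder-Narasimhan factors by Langton's theorem, and multiply the extension classes by high powers of $t$. Lemma \ref{lem:left} gives an extension $E'$ with this boundary value, on a model whose positions are at most some $x_1$. Its pull-backs are balanced beyond $x_1$. Choose $a$ so that
\[t^aE'\subseteq E^x\subseteq t^{-a}E'\]
at all positions $\le x_1$. By Lemma \ref{lem:unique}(1) this holds at all positions, for every $x>x_1$.

For large $x$ there is an interval $[y,y+\ell]\subseteq[x_1,x]$, with $\ell>2a$, whose interior contains no non-trivial bubble of $E^x$. Put both sheaves on a model $\cW$ in which this interval is a single node $zz'=t^\ell$. Let $\cW^\flat$ be obtained by contracting all components to the right of $y$. Then $\overline\cW=\cW^\flat\otimes R/t^\ell$ is a closed subscheme of both models. The restriction $\bar E$ of $E^x$ to $\overline\cW$ is flat over $R/t^\ell$, by transversality.

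Let $\psi:\bar E\to E'|_{\overline\cW}$ be the restriction of $t^a:E^x\to E'$. Its kernel is killed by $t^{2a}$, so it lies in $\mathfrak m\bar E$, where $\mathfrak m\subseteq R$ is the maximal ideal. On $\cW^\flat$, let $\tilde E\subseteq E'$ be the preimage of the image of $\psi$. It contains $t^{2a}E'$, so $t^\ell E'\subseteq\mathfrak m\tilde E$. It follows that
\[\tilde E/\mathfrak m\tilde E\cong\bar E/\mathfrak m\bar E .\]
So $t^{-a}\tilde E$ is a flat extension of $E_K$ whose special fibre is the part of $E^x$ to the left of the chosen node. It has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Proposition \ref{prop:bounded} shows that $\fM_0$ and $\fM_\pm(v_\pm)$ have finite type. (For a pair, attach a trivial $\Delta$ at the boundary.)

Consider a $\gamma$-stable sheaf on $X_K$, or a stable sheaf on a chain over $K$. For $\fM_+$, suppose that an extension of the boundary value is also given. We extend the sheaf one component at a time, from left to right.
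\begin{itemize}
\item On $X_K$ or $X_{-,K}$, Lemma \ref{lem:langton} gives a good lattice.
\item On any other component, the left boundary value has already been extended, and Lemma \ref{lem:left} gives a good lattice.
\item We then apply Proposition \ref{prop:exist} if the component has no right boundary, and Lemma \ref{lem:right} if it has one.
\end{itemize}
Glue these extensions and contract the trivial bubbles. The limit of a non-trivial bubble contains a non-trivial bubble, so the generic fibre is unchanged. This gives a stable limit.

Given two stable limits, pull them back to common regular models. After one rescaling, Lemma \ref{lem:unique} shows from left to right that all lattices agree. So the sheaves agree. Both limits are recovered by contracting trivial bubbles, so the isomorphism over $K$ extends.

The diagonals of $\fM_0$, of $\fM_-$ and of $\fM_+\to\fB$ are therefore proper. Their stabilizers are affine, hence finite. This proves (2) and (3), and shows that $\fM_0$ is a proper Deligne-Mumford stack.

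For (1), work first over the completion of $C$ at $0$. Let $\fU$ be a quasi-compact open substack of the stack of transverse sheaves, with special fibre $\fM_0$. We have just seen that every $\gamma$-stable sheaf with determinant $\cL$ and class $v$ specializes into $\fM_0$.

Conversely, a sheaf on the generic fibre which specializes into $\fM_0$ is $\gamma$-stable, since a destabilizing subsheaf would specialize to one on $X_-$. It has determinant $\cL$ because $H^1(\cO_{X_0})=0$. It has class $v$ by the first assertion of Lemma \ref{lem:hodge}, whose proof does not use properness.

In particular these sheaves are bounded. As $\gamma$-slopes are discrete, they are all stable for $\gamma+\eta H^3$ for one small $\eta>0$. That condition is open by Grothendieck's lemma. Remove from the generic fibre of $\fU$ the sheaves which fail it; they form a closed subset of $\fU$. Now $\fU$ is separated and Deligne-Mumford, with proper special fibre.

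By \cite[5.5.1]{EGA}, applied to a finite cover by a scheme, $\fU$ is the disjoint union of a proper stack $\fM$ and a stack with empty special fibre. The generic fibre of $\fM$ consists of the sheaves which specialize into $\fM_0$, as required. The construction descends to an \'etale neighbourhood of $0$. \qed

\section{Appendix on Lagrangian classes}\label{sec:lag}
This section proves Theorem \ref{thm:C}.

\subsection{Existence of charts}
\begin{lemma}\label{lem:chart}
Let $Z\to\fB$ be smooth, with $Z$ an affine derived scheme. Let $Z\to U$ be a closed embedding in a smooth affine variety, and let $I$ be the ideal of its truncation. There is a function $f_0$ on $U$ such that every $f\in f_0+I^2$ fits in an isotropic correspondence $\Crit(f)\leftarrow Z\to\fB$. On the open set where $\ker\mathrm{Hess}(f)=T_xZ$, the correspondence is Lagrangian, and its left arrow is an open embedding on truncations.
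\end{lemma}
\begin{proof}
An exact $(-1)$-shifted 2-form on $Z$ is a point of the fibre of $d:\cO_Z\to\LL_Z$. Let $\cO'$ be the fibre of $\cO_Z\to\LL_{Z/U}$, which is a square-zero extension of $\cO_Z$. Then such a form is an element of $\cO'$ together with a null-homotopy of its differential in $\Omega_U|_Z$.

The map $\cO_U\to\pi_0\cO'$ kills $I^2$. It is surjective, because the fibre of $\cO_U\to\cO_Z$ surjects on $\pi_0$ onto $\LL_{Z/U}[-1]$. Let $f_0$ lift the element given by the form of $\fB$. For any other lift $f$, the null-homotopy of $df|_Z$ is a map $Z\to\Crit(f)$. It pulls back the canonical exact form to the form of $\fB$.

The correspondence is Lagrangian when
\[\TT_Z\to\TT_{\Crit(f)}\oplus\TT_\fB\to\LL_Z[-1]\]
is an exact triangle at every point. In degrees $1,2$, the map $\TT_Z\to\TT_\fB$ is bijective on cohomology, by smoothness. In degrees $-1,0$, the map $\TT_Z\to\TT_{\Crit(f)}$ is bijective, by the condition on the Hessian. Dually, $\TT_\fB\to\LL_Z[-1]$ is bijective in degrees $-1,0$, and $\TT_{\Crit(f)}\to\LL_Z[-1]$ is bijective in degrees $1,2$. So the sequence is short exact in every degree.

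Consequently $\LL_{Z/\Crit(f)}\cong T_{Z/\fB}[2]$, and the closed embedding of truncations is \'etale.
\end{proof}

\begin{proposition}
$\fB$ has charts of every level $n$.
\end{proposition}
\begin{proof}
By boundedness, the truncation of $\fB$ is the quotient of an open subset of a Quot scheme by a projective linear group. Take an algebraic approximation to the Borel construction, and then a Jouanolou torsor. This gives a smooth map $Z_0\to\fB$ from an affine scheme, whose fibres are acyclic in a range of degrees as large as we like. As $Z_0$ is affine, the map extends to a smooth map of derived stacks.

Embed $Z_0\subseteq\mathbb A^m$ with ideal $(g_1,\dots,g_k)$, and take $f_0$ as in Lemma \ref{lem:chart}. Let $\mathrm{Gr}$ be the affine variety of idempotent $b\times b$ matrices of rank $a$, where $b\gg a\gg n$. Let $V$ be its tautological bundle. Let $S\to\mathrm{Gr}$ be the bundle of quadratic forms $\beta$ on $\cO^k\oplus V$. On $\mathbb A^m\times\mathrm{Tot}_S(V)$ put
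\[f(x,\beta,y)=f_0(x)+\beta\big(g_1(x),\dots,g_k(x),y\big).\]
Lemma \ref{lem:chart} applies to $Z_0\times S$ and $f$. Let $Z\subseteq Z_0\times S$ be the open set which it describes. Let $U$ be a neighbourhood of $Z$ containing no other critical points. The canonical exact structure makes the critical value zero.

Fix $x\in Z_0$ and put $N_x=\C^m/T_xZ_0$, which embeds in $\C^k$ by $dg$. The Hessian of $f$ induces a quadratic form on $N_x\oplus V$. This form depends on $\beta$ through a surjective affine map. So the fibre of $Z\to Z_0$ is homotopy equivalent to the space of pairs consisting of a point of $\mathrm{Gr}$ and a non-degenerate form on $N_x\oplus V$.

The map $\mathrm{Gr}\to BGL_{a+\dim N_x}$ classifying $N_x\oplus V$ is highly connected. Hence so is the map from this space of pairs to $BO_{a+\dim N_x}$. Its rational cohomology in low degrees is therefore freely generated by $p_i=c_{2i}(V)$. The Leray-Hirsch argument below gives the same conclusion for the fibres of $Z\to\fB$.
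\end{proof}

Let $\pi$ be a smooth map satisfying Definition \ref{def:chart}(iii). The stalks of $\pi_!\pi^!\Q$ compute the homology of the fibres, and $\pi_*\pi^*F=R\mathcal Hom(\pi_!\pi^!\Q,F)$. So if $F$ lies in degrees $\geq a$, the map
\[H^*(F)\otimes\Q[p_1,p_2,\dots]\to H^*(\pi^*F)\]
is bijective in degrees $<a+n$. In this range, taking the constant term defines a left inverse $\ct$ of $\pi^*$, which kills all multiples of the $p_i$. The same holds after any base change of $\pi$.

\subsection{Virtual pull-back with a potential}
Let $g:L\to B$ be as in Section 2.3, with a potential $f$. Put $B^+=\{\re f\geq0\}$. The restriction of $\DD_{B^+}$ to $f^{-1}(0)$ is the vanishing cycle complex $\phi_f(\DD_B)$.

On the deformation of $B$ to the cone $\fC$, with parameter $t$, the function $f/t^2$ is regular and restricts to $q$ at $t=0$. Let $D^+$ be the locus where $t\in[0,\infty)$ and $\re(f/t^2)\geq0$. Over $t>0$ it is $B^+\times(0,\infty)$, and there the pull-back of $\DD_{B^+}$ is identified with the relative dualizing complex $t^!\Q$.

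The constant sheaf on $[0,\infty)$ is the direct image of its restriction to $(0,\infty)$. The same is then true of $t^!\Q$. So this identification extends \emph{uniquely} to a morphism over $D^+$. Restrict it to $t=0$, push forward along $\fC\cap\fN^+\subseteq\fN^+$, and apply Lemma \ref{lem:thom}. We obtain
\[\lambda:g^*\phi_f(\DD_B)\to\DD_L\otimes\fo[-\vd].\]
For $f=0$, this sends $[B]$ to $[L]^{\vir}$.

By the uniqueness of the extension, $\lambda$ commutes with push-forward from a closed substack of $B$. For the same reason it commutes with exterior products, through the inclusions
\[B_1^+\times B_2^+\subseteq(B_1\times B_2)^+,\qquad\fN_1^+\times\fN_2^+\subseteq(\fN_1\times\fN_2)^+ .\]
The first of these induces the Thom-Sebastiani isomorphism \cite{Mas}.

\subsection{Proof of Theorem \ref{thm:C}}
Fix a chart. Put $u=\dim U$ and $k=\dim(Z/\fB)$, and let $L_\pm=\fM_\pm\times_\fB Z$. We keep the names $\pi$ and $\rho_\pm$ for the base changes of these maps.

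\emph{Step 1: potentials.} By composition of correspondences, $L_\pm$ is Lagrangian in $\Crit(f)\times\fA_\pm$ relative to $\fA_\pm$. As $\Crit(f)\to U$ is a Lagrangian fibration, $L_\pm\to U\times\fA_\pm$ is $(-2)$-shifted symplectic \cite[Corollary A]{Pa}, \cite{CZZ}. It has virtual dimension $\vd_\pm+k-u$ and orientation system $\fo_\pm\otimes\mathfrak q$.

The volume forms of $X_\pm$ have opposite residues on $Y$. With a suitable choice of sign for the form on $Y$, we claim that $L_-$ has potential $f$ and $L_+$ has potential $-f$.

In de Rham cohomology, the Lagrangian fibration structure of $\Crit(f)$ differs from its exact structure by $f$. All the other homotopies which enter the symplectic form of $L_\pm$ are defined relative to $\fA_\pm$. So the element $f_x$ of Lemma \ref{lem:pot} is $\mp f$ plus a formal function on a chart of $\fA_\pm$.

Use the chart $\mathbb A^j$ of smoothing parameters, with $x$ over the origin. The torus $(\C^*)^j$ acts on the whole structure, and $f_x$ is locally constant along the fibre. So this formal function is torus invariant, hence constant. It vanishes at the origin, so it is zero. This proves the claim.

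\emph{Step 2: definitions.} Put $K_-=\phi_f(\DD_U)$ and $K_+=\phi_{-f}(\DD_U)$, viewed on $Z$. By \eqref{eq:phi}, $K_-\otimes\mathfrak q=\pi^*\varphi[k+u]$. We have maps
\[\lambda_\pm:\rho_\pm^*K_\pm\to\DD_{L_\pm}\otimes\fo_\pm\otimes\mathfrak q\,[u-k-\vd_\pm].\]
The map $\lambda_-$ can be rewritten as $\rho_-^*\pi^*\varphi\to\pi^*\DD_{\fM_-}\otimes\fo_-[-\vd_-]$. For $\alpha\in H^j(\fB,\varphi)$ we obtain $\ct\lambda_-(\pi^*\alpha)\in H_{\vd_--j}(\fM_-,\fo_-)$. As $\fM_-$ is proper, we can define
\[\langle Z_-(\tau_-),\alpha\rangle=\int_{\ct\lambda_-(\pi^*\alpha)}\tau_- .\]

The function $f(x)-f(y)$ vanishes on the diagonal of $U\times U$. By Thom-Sebastiani, the class of the diagonal is a morphism
\[\chi:\mathrm{diag}_*\Q_Z[2u]\to K_-\boxtimes K_+ .\]
Equivalently, it is a morphism from the Verdier dual of $K_+$ to $K_-[-2u]$. Compose this with the dual of $\lambda_+$. Since $\rho_+$ is proper and Deligne-Mumford, we get
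\[\lambda^+:\rho_{+*}\fo_+[\vd_+]\to\pi^*\varphi .\]
We define $Z_+(\tau_+)=\ct\lambda^+(\pi^*\tau_+)$.

\emph{Step 3: comparison of virtual classes.} Consider the derived stacks
\[P=\fM_-\times_\fB\fM_+,\qquad P'=L_-\times_UL_+,\qquad P''=P\times_\fB Z=L_-\times_ZL_+ .\]
We regard $P$ over $\fA_-\times\fA_+$, and the other two over $U\times\fA_-\times\fA_+$. Then $P'$ is $(-2)$-shifted symplectic with potential $0$. The map $P''\to P'$ is an isomorphism on truncations, and $\pi:P''\to P$ is smooth. We claim, as in the functoriality theorem of \cite{Pa}, that
\begin{equation}\label{eq:pull}
[P']^{\vir}=\pi^*[P]^{\vir}.
\end{equation}

The two symplectic forms agree on $P''$, because the two copies of the homotopy coming from $Z$ cancel. Let $\fN,\fN',\fN''$ be the three cone stacks. The map $\fN''\to\fN'$ is a closed embedding, since $\TT_{P''/P'}$ lies in degrees $\geq2$. The map $\fN''\to\pi^*\fN$ is a torsor under the vector bundle stack $[T_U/T_{Z/\fB}]$. The intrinsic normal cone of $P'$ is the preimage in $\fN''$ of that of $P$ \cite[Proposition 3.14]{BF}.

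At each point, $H^1(\TT_{P''})$ is a subspace of the quadratic space $H^1(\TT_{P'})$. It surjects onto $H^1(\TT_P)$ with isotropic kernel $\Lambda$. The virtual dimensions of $P'$ and $P$ differ by $2(k-u)$, and a dimension count gives $H^1(\TT_{P''})=\Lambda^\perp$. By the proof of Lemma \ref{lem:thom}, the isomorphisms of that lemma for $P$ and for $P'$ then correspond through $\fN''$. This proves \eqref{eq:pull}.

\emph{Step 4: gluing.} Since $\lambda$ commutes with products and with push-forward from the diagonal of $U\times U$,
\[(\lambda_-\boxtimes\lambda_+)(\chi)=[P']^{\vir}\]
as classes with support on $P'\subseteq L_-\times L_+$. Up to shifts and twists, base change identifies $H_*^{BM}(P')$ with $\mathrm{Hom}(\rho_{+*}\Q,\rho_{-*}\DD_{L_-})$. Under this identification the left side is the composite $\lambda_-\circ\lambda^+$.

Let $\mathrm{pr}:P\to\fM_-$ be the projection, which is proper. With \eqref{eq:pull} we obtain
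\[\lambda_-\lambda^+(\pi^*\tau_+)=\pi^*\mathrm{pr}_*\big(\tau_+\cap[P]^{\vir}\big).\]
The class $\lambda^+(\pi^*\tau_+)$ differs from $\pi^*Z_+(\tau_+)$ by multiples of the $p_i$. The map $\lambda_-$ is a morphism of sheaves over $Z$, so it is linear in the $p_i$. Taking constant terms gives
\[\ct\lambda_-\big(\pi^*Z_+(\tau_+)\big)=\mathrm{pr}_*\big(\tau_+\cap[P]^{\vir}\big).\]
Pairing with $\tau_-$ proves the theorem. \qed

\end{document}
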